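\documentclass[10pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\les}{\lesssim}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\tilde}{\widetilde}

\title{A Piecewise Constant Proof of the Intermittent Onsager Theorem}
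\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short and self-contained proof of the intermittent Onsager theorem of Novack and Vicol. In every dimension $d\geq 2$, we construct non-conservative weak solutions of the incompressible Euler equations which lie in $C^0_t(H^\beta\cap L^r)$ for all $\beta<1/2$ and all $r<\infty$ simultaneously, and whose initial and final values are as close as we wish in $L^2$ to prescribed fields. Every approximate solution in the scheme is constant on polyhedral cells of space-time. On each cell, a single shear flow removes the whole Reynolds stress. A quadratic box spline cuts this flow off in a layer whose width is comparable to one wavelength, and the new stress is again piecewise constant and confined to that layer. The regularity of the limit follows by counting cells.
\end{abstract}

\maketitle

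\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the incompressible Euler equations
\begin{equation}\label{eq:Euler}
\partial_t v+\div(v\otimes v)+\nabla p=0\,,\qquad \div v=0
\end{equation}
on the torus $\T^d=\R^d/2\pi\Z^d$, with $d\geq 2$. By a weak solution we mean a field $v\in C([0,T];L^2(\T^d))$ which, together with an integrable pressure $p$, satisfies \eqref{eq:Euler} in the sense of distributions on $(0,T)\times\T^d$. Regularity will be measured in the Besov norms
\[
\norm{f}_{B^s_{r,\infty}}=\norm{f}_{L^r}+\sup_{y\neq0}|y|^{-s}\norm{f(\cdot+y)-f}_{L^r}\,,\qquad 0<s<1\,,\quad 1\leq r<\infty\,.
\]

Onsager~\cite{Onsager} predicted that one third of a derivative is the threshold for conservation of kinetic energy. Constantin, E, and Titi~\cite{CET} proved conservation for weak solutions in $L^3_tB^s_{3,\infty}$ with $s>1/3$. The first non-conservative solutions are due to Scheffer~\cite{Scheffer} and Shnirelman~\cite{Shnirelman}. The convex integration program of De~Lellis and Sz\'ekelyhidi~\cite{DLS09,DLS13} then led to such solutions in $C^0_tC^s$ for every $s<1/3$. This was achieved by Isett~\cite{Isett} in three dimensions, see also~\cite{BDSV}, and by Giri and Radu~\cite{GR} in two.

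Turbulent flows are intermittent, in that their regularity depends on the integrability exponent with which it is measured. Building on~\cite{BMNV}, Novack and Vicol~\cite{NV} reached the Onsager threshold with solutions of this kind. Their intermittent Onsager theorem~\cite[Theorem~1.1]{NV} provides, for $d=3$ and each $\beta\in(0,1/2)$, a weak solution in $C^0_t(H^\beta\cap L^{\frac{2-2\beta}{1-2\beta}})$ which joins any two $L^2$ neighborhoods of solenoidal, mean-free fields. A second construction of intermittent solutions at the threshold was given by Giri, Kwon, and Novack~\cite{GKN1}. Both are long and delicate Nash iterations.

The purpose of this paper is to give an elementary proof of the theorem of~\cite{NV}, in the following stronger form.

\begin{theorem}[\bf Main result]\label{thm:main}
Let $d\geq2$, $T>0$, and $\epsilon>0$, and let $v_{\rm start},v_{\rm end}\in L^2(\T^d)$ be divergence-free with zero mean. Then \eqref{eq:Euler} has a weak solution $v$ of zero mean such that
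\begin{equation}\label{eq:endpoints}
\norm{v(0)-v_{\rm start}}_{L^2}\leq\epsilon\,,\qquad \norm{v(T)-v_{\rm end}}_{L^2}\leq\epsilon\,,
\end{equation}
and
\begin{equation}\label{eq:regularity}
v\in C([0,T];B^s_{r,\infty}(\T^d))\qquad\text{for all}\quad 1\leq r<\infty\quad\text{and}\quad 0<s<1/r\,.
\end{equation}
In particular, $v\in C([0,T];H^\beta\cap L^r)$ for all $\beta<1/2$ and all $r<\infty$.
\end{theorem}

The last sentence follows from the embedding $B^s_{2,\infty}\subset H^\beta$ for $\beta<s$. Taking $d=3$ and $r=\frac{2-2\beta}{1-2\beta}$ gives the theorem of~\cite{NV}. Taking $r=3$ in \eqref{eq:regularity} gives the flexible side of the $L^3$-based Onsager conjecture.

\begin{remark}[\bf Sharpness]
If the $L^2$ norms of $v_{\rm start}$ and $v_{\rm end}$ differ by more than $2\epsilon$, then $v$ does not conserve energy. In that case $v\notin L^\infty_tB^s_{r,\infty}$ whenever $sr>1$. Otherwise, H\"older's inequality for differences, combined with \eqref{eq:regularity} at an integrability exponent on the other side of $3$, would put $v$ in the class covered by~\cite{CET}. The line $sr=1$ is the scaling of the $\beta$-model~\cite{FSN} with singularities of codimension one. Its endpoint space $BV\cap L^\infty$ is conservative~\cite{DI}.
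\end{remark}

\begin{remark}[\bf Scope]
Our solutions are built from vortex sheets. We do not claim that they are continuous or bounded, so the theorem does not recover the H\"older results of~\cite{Isett,GR}. We also do not prescribe the energy profile, or impose the local energy inequality obtained in~\cite{GKN2}.
\end{remark}

\subsection{Outline of the proof}
As in~\cite{DLS09}, we split \eqref{eq:Euler} into the linear system
\begin{equation}\label{eq:linear}
\partial_tv+\div M=0\,,\qquad\div v=0\,,
\end{equation}
where $M$ is a symmetric matrix, and the pointwise requirement that the stress $M-v\otimes v$ be a multiple of the identity. We work only with solutions of \eqref{eq:linear} which are constant on convex polyhedra in space-time, called cells. The proof rests on three observations.

First, \emph{one shear flow removes the entire stress on a cell}. After a Galilean transformation, the velocity on the cell is zero. After moving the smallest eigenvalue of the stress into the pressure and rotating, the stress is $R=\diag(b_1,\dots,b_{d-1},0)$ with $b_i\geq0$. This matrix is the average of $W\otimes W$ for a mean-free, piecewise constant shear flow $W(x_d)$ orthogonal to $e_d$. The flow $W(\lambda x_d)$ solves \eqref{eq:Euler} exactly, at any frequency $\lambda$.

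Second, \emph{the shear flow can be cut off within the class of piecewise constant solutions of \eqref{eq:linear}}. We obtain it from a potential of second order, expand the potential in translates of a quadratic box spline at scale $\lambda^{-1}$, and discard the translates which come close to the boundary of the cell. The equations now hold exactly, except in a boundary layer of width $O(\lambda^{-1})$. In this layer the stress is piecewise constant, and it may be larger than the bound we had before, but only by a dimensional factor.

Third, \emph{the boundary layer has codimension one}. A cell of diameter $\lambda_q^{-1}$ leaves behind $O((\lambda_{q+1}/\lambda_q)^{d-1})$ cells of diameter $\lambda_{q+1}^{-1}$ at each time. Up to factors $C^q$, the increment $w_{q+1}$ therefore has amplitude $1$, frequency $\lambda_{q+1}$, and support of measure $\lambda_q^{-1}$. Hence
\[
\norm{w_{q+1}}_{B^s_{r,\infty}}\les C^q\lambda_q^{-1/r}\lambda_{q+1}^{s}\,.
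\]
With $\lambda_q=a^{q^2}$, this is summable for every $s<1/r$. To have these bounds at every time, we arrange that no face of any cell lies in a plane $t=\text{const}$.

\subsection{Comparison with earlier works}

\subsubsection{Nash schemes}
In~\cite{BMNV,NV,GKN1}, the velocity and the stress are smooth and vary throughout the region being corrected. This produces transport, Nash, and oscillation errors. Controlling them requires local flow maps, material derivative estimates of high order, a localized inverse divergence, corrections at intermediate frequencies, and a procedure for keeping pipes apart. None of these enters our proof, since the background is constant on each cell and different cells are disjoint. Intermittency comes from the geometry of the boundary layers, while the building block itself is not concentrated. We do share with those works the idea, due to Daneri and Sz\'ekelyhidi~\cite{DS}, of realizing the whole stress at once by a stationary Euler flow. For a recent Nash scheme concerning intermittency in the two-dimensional stochastic equations, see~\cite{LZ}.

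\subsubsection{Differential inclusions}
The formulation \eqref{eq:linear}, and the localization of plane waves by second order potentials, come from~\cite{DLS09}. Piecewise affine constructions are classical for gradient inclusions~\cite{MS}, and have analogues for solenoidal fields~\cite{MP}. An iteration in which the set of errors shrinks while the values on it grow appears in~\cite{KMSX}. The closest precedent for our regularity argument is the work of R\"uland, Zillinger, and Zwicknagl~\cite{RZZ1,RZZ2} in elasticity. They interpolate between the $L^1$ decay and the $BV$ growth of piecewise affine iterates, and obtain $W^{s,r}$ regularity when $sr$ is below a positive threshold. We use the same interpolation. The threshold here is $1$ because a single lamination reaches exact states everywhere outside a layer whose width is comparable to one wavelength.

\subsubsection{Splines}
Box splines, and the identities for them used in Lemma~\ref{lem:spline}, are classical~\cite{BH,BHR}. We include the short proofs. No result from the convex integration literature is used below.

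\section{Inductive assumptions and the proof of the main theorem}\label{sec:induction}

\subsection{Notation}
Points of space-time are written $z=(t,x)\in\R^{1+d}$, and $e_0,e_1,\dots,e_d$ is the standard basis. The slice of a set $\Omega$ at time $t$ is $\Omega(t)=\{x:(t,x)\in\Omega\}$. Matrices carry the operator norm. We write $|Df|$ for the total variation of a function of $x$ over its whole domain, and set $\norm{f}_{BV}=\norm{f}_{L^1}+|Df|$. Unless stated otherwise, implicit constants in $\les$ depend only on $d$.

A \emph{state} is a pair $U=(v,M)$ consisting of a vector and a symmetric matrix. It has \emph{amplitude at most $\sigma$} if $|v|\leq\sigma$ and $|M|\leq\sigma^2$. Its \emph{defect} $\DD(U)$ is the difference between the largest and the smallest eigenvalue of $M-v\otimes v$. The defect is continuous in $U$, and it is at most $4\sigma^2$ if the amplitude is at most $\sigma$. A state is \emph{exact} if $\DD(U)=0$, that is, if $M=v\otimes v+p\,\Id$ for some $p\in\R$. A \emph{subsolution} is a locally integrable field of states which solves \eqref{eq:linear} in distributions. We impose no sign condition on the stress.

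A hyperplane of the form $\{x\cdot\nu=ct+c'\}$ with $|\nu|=1$ is said to have \emph{speed} $|c|$. Every hyperplane has this form, except for the \emph{horizontal} ones $\{t=\text{const}\}$. An \emph{$(\ell,\sigma)$-cell} is a nonempty bounded set $\Omega\subset\R^{1+d}$ such that
\begin{itemize}
\item $\Omega$ is a finite intersection of open half-spaces, whose boundaries have speed at most $\sigma$;
\item every slice $\Omega(t)$ has diameter at most $\ell$.
\end{itemize}
When $\ell\leq1$, a cell projects injectively to $\R\times\T^d$, and we identify it with its image. A \emph{step function} is a finite linear combination of indicator functions of cells. Pointwise statements about piecewise constant functions are understood away from the faces of the cells. No face is horizontal, so such statements hold almost everywhere on \emph{every} time slice.

\subsection{Inductive assumptions}
Let $K=K(d)\geq2$ be the constant from Lemma~\ref{lem:cell} below. Given $a\geq2$ and $\sigma_0,N_0\geq1$, set
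\begin{equation}\label{eq:parameters}
\lambda_q=a^{q^2}\,,\qquad \sigma_q=K^q\sigma_0\,,\qquad N_q=K^q\lambda_q^{d-1}N_0\,.
\end{equation}
At level $q\geq0$ we have a subsolution $U_q=(v_q,M_q)$ on $\R\times\T^d$, and a finite family $\CC_q$ of disjoint $(\lambda_q^{-1},\sigma_q)$-cells in $\R\times\T^d$, whose union is denoted by $A_q$. We assume the following.
\begin{enumerate}[(H1)]
\item On $[0,T]\times\T^d$, the field $U_q$ agrees with a step function, and $v_q$ has zero spatial mean.
\item On each cell of $\CC_q$, the field $U_q$ is constant and has amplitude at most $\sigma_q$.
\item $U_q$ is exact almost everywhere in $([0,T]\times\T^d)\setminus A_q$.
\item For every $t$, at most $N_q$ cells $\Omega\in\CC_q$ have $\Omega(t)\neq\emptyset$.
\end{enumerate}
Since $\lambda_0=1$, the assumptions at level $0$ do not involve $a$.

\subsection{Main inductive proposition}

\begin{proposition}[\bf Inductive step]\label{prop:step}
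If $(U_q,\CC_q)$ satisfies {\rm(H1)--(H4)} at level $q$, then there is a pair $(U_{q+1},\CC_{q+1})$ which satisfies them at level $q+1$, with $A_{q+1}\subset A_q$. The increment $(w_{q+1},S_{q+1})=U_{q+1}-U_q$ vanishes outside $A_q$, and at all times it obeys
\begin{equation}\label{eq:step}
|w_{q+1}|\leq K\,\DD(U_q)^{1/2}\,,\qquad |S_{q+1}|\leq K\sigma_q^2\,,\qquad |Dw_{q+1}(t)|\leq K\sigma_qN_q\lambda_q^{-d}\lambda_{q+1}\,.
\end{equation}
\end{proposition}

\begin{proposition}[\bf Base case]\label{prop:base}
Let $v_{\rm start},v_{\rm end},T,\epsilon$ be as in Theorem~\ref{thm:main}, and let $\eta>0$. There are $\sigma_0,N_0\geq1$ and a pair $(U_0,\CC_0)$ satisfying {\rm(H1)--(H4)} at level $0$, such that
\begin{equation}\label{eq:base}
\norm{v_0(0)-v_{\rm start}}_{L^2}\leq\frac\epsilon2\,,\qquad \norm{v_0(T)-v_{\rm end}}_{L^2}\leq\frac\epsilon2\,,\qquad \DD(U_0)\leq\eta\quad\text{on }\{0,T\}\times\T^d\,.
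\end{equation}
\end{proposition}

The rest of the paper is arranged as follows.
\begin{itemize}
\item Section~\ref{sec:blocks} constructs the potentials, the spline, and the shear flows.
\item Section~\ref{sec:step} treats a single cell, and deduces Proposition~\ref{prop:step}.
\item Section~\ref{sec:base} proves Proposition~\ref{prop:base}.
\item Appendix~\ref{sec:appendix} records an interpolation inequality and a covering bound.
\end{itemize}

\subsection{Proof of the main theorem}
Choose $\eta$ so that $(2\pi)^{d/2}K\eta^{1/2}\leq\epsilon/4$, and let $(U_0,\CC_0)$ be given by Proposition~\ref{prop:base}. For $a\geq2$ to be fixed at the end, apply Proposition~\ref{prop:step} repeatedly. In this proof, norms are uniform in $t\in[0,T]$. Implicit constants may depend on $d$, $\sigma_0$, and $N_0$, but not on $q$ or $a$.

By (H4) and \eqref{eq:parameters},
\begin{equation}\label{eq:volume}
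|A_q(t)|\les N_q\lambda_q^{-d}\les K^q\lambda_q^{-1}\,.
\end{equation}
On $A_q$ we have $\DD(U_q)\leq4\sigma_q^2$. Thus \eqref{eq:step} and \eqref{eq:volume} give
\begin{equation}\label{eq:increments}
\begin{aligned}
\norm{w_{q+1}}_{L^\infty}&\les K^q\,,&\qquad \norm{w_{q+1}}_{L^1}&\les K^{2q}\lambda_q^{-1}\,,\\
\norm{w_{q+1}}_{BV}&\les K^{2q}\lambda_q^{-1}\lambda_{q+1}\,,&\qquad \norm{S_{q+1}}_{L^1}&\les K^{3q}\lambda_q^{-1}\,.
\end{aligned}
\end{equation}
Let $1\leq r<\infty$ and $0<s<1/r$. By (H1) and Lemma~\ref{lem:interpolation}, each $v_q$ lies in $C([0,T];B^s_{r,\infty})$, and
\[
\norm{w_{q+1}}_{B^s_{r,\infty}}\les K^{2q}\lambda_q^{-1/r}\lambda_{q+1}^s=K^{2q}a^{-q^2/r+s(q+1)^2}\,.
\]
The right side is summable in $q$. Hence $v_q$ converges to a mean-free field $v$ which satisfies \eqref{eq:regularity}. By \eqref{eq:increments}, $M_q$ also converges in $L^\infty_tL^1$ to some $M$, and $U=(v,M)$ solves \eqref{eq:linear} on $(0,T)\times\T^d$.

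The sets $A_q$ decrease, so $U=U_q$ outside $A_q$. By (H3) and \eqref{eq:volume}, $U$ is exact almost everywhere. Therefore $M=v\otimes v+p\,\Id$ with $p=(\operatorname{tr}M-|v|^2)/d$ integrable, and $v$ is a weak solution of \eqref{eq:Euler}.

Finally, let $\tau\in\{0,T\}$. The first bound in \eqref{eq:step}, together with \eqref{eq:base} and the choice of $\eta$, gives $\norm{w_1(\tau)}_{L^2}\leq\epsilon/4$. For the other increments, \eqref{eq:increments} gives
\[
\sum_{q\geq1}\norm{w_{q+1}}_{L^2}\les\sum_{q\geq1}K^{3q/2}a^{-q^2/2}\,.
\]
The right side tends to $0$ as $a\to\infty$, so we may fix $a$ such that the left side is at most $\epsilon/4$. Then \eqref{eq:endpoints} follows from \eqref{eq:base}. \qed

\section{Building blocks}\label{sec:blocks}

\subsection{Potentials}
For a state-valued distribution $\Phi=(Z,Y)$, put $X=\partial_tZ+\div Y$ and define
\begin{equation}\label{eq:L}
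\LL\Phi=\Bigl(\Delta Z-\nabla\div Z\,,\ \ \Delta Y-\nabla X-(\nabla X)^T+\div(X+\partial_tZ)\,\Id\Bigr)\,.
\end{equation}
Here $\nabla$, $\div$, and $\Delta$ act in $x$. Note that $\LL\Phi$ is a fixed linear function of the space-time Hessian $\nabla_z^2\Phi$, and that its velocity component involves only $Z$.

\begin{lemma}[\bf Potentials for the linear system]\label{lem:potential}
For every $\Phi$, the pair $\LL\Phi$ solves \eqref{eq:linear}. If $\Phi$ itself solves \eqref{eq:linear}, then $\LL\Phi=\Delta\Phi$.
\end{lemma}

\begin{proof}
The first component of \eqref{eq:L} is divergence-free. The divergence of the second is
\[
\Delta\div Y-\Delta X+\nabla\div\partial_tZ=-\partial_t(\Delta Z-\nabla\div Z)\,.
\]
If $\Phi$ solves \eqref{eq:linear}, then $X=0$ and $\div Z=0$, which gives the second claim.
\end{proof}

\subsection{A quadratic spline}
We fix vectors $\xi_1,\dots,\xi_{d+3}\in\Z^{1+d}$ such that
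\begin{itemize}
\item any $d+1$ of them are linearly independent;
\item all of them have a nonzero time component;
\item $\xi_i\cdot e_d=0$ for $i\leq d$, and $\xi_i\cdot e_d=1$ for $i>d$.
\end{itemize}
For the first $d$ vectors, take $e_0,e_0+e_1,\dots,e_0+e_{d-1}$. Choose the other three successively in $\Z^{1+d}\cap\{x_d=1\}$, avoiding $\{t=0\}$ and the span of any $d$ earlier vectors. This is possible because $\Z^d$ is not covered by finitely many proper affine subspaces. Set $\rho=\sum_i|\xi_i|\geq1$.

Each choice of $d$ of the vectors spans a hyperplane, for which we pick a normal $m\in\Z^{1+d}\setminus\{0\}$. The \emph{mesh} consists of the hyperplanes $\{m\cdot z=n\}$, for these finitely many $m$ and all $n\in\Z$. None of them is horizontal, so their speeds are $\les1$. The connected components of the complement of the mesh are the \emph{mesh cells}.

Let $\mu_i$ be the uniform probability measure on the segment $[0,\xi_i]$. The box spline $B=\mu_1*\dots*\mu_{d+3}$ is a bounded function supported in $\{|z|\leq\rho\}$. For a function $F$ on $\Z^{1+d}$, and for a smooth function $f$ on $\R^{1+d}$ and $h>0$, define
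\[
QF(z)=\sum_{k\in\Z^{1+d}}F(k)B(z-k)\,,\qquad Q_hf(z)=\sum_{k\in\Z^{1+d}}f(hk)B(z/h-k)\,.
\]
These operators act componentwise on vector-valued functions. The value $QF(z)$ depends only on the $F(k)$ with $|k-z|\leq\rho$.

\begin{lemma}[\bf Properties of the spline]\label{lem:spline}
The mesh cells have diameter at most $\rho$, and the following hold.
\begin{enumerate}[(1)]
\item\label{item:constant} The distributional Hessian $\nabla_z^2QF$ is a function. It is constant on each mesh cell, and $|\nabla_z^2QF|\les\sup|F|$.
\item\label{item:flat} If $F(k)=g(k_d)$ depends only on the last coordinate of $k$, then for $n\in\Z$ and $n<x_d<n+1$,
\[
\nabla_z^2QF=\bigl(g(n)-2g(n-1)+g(n-2)\bigr)\,e_d\otimes e_d\,.
\]
\item\label{item:approx} If $f$ is smooth, then $\nabla_z^2Q_hf\to\nabla_z^2f$ uniformly on bounded sets as $h\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\neq j$, let $P_{ij}$ be the parallelepiped spanned by the $d+1$ vectors other than $\xi_i$ and $\xi_j$. The convolution of the corresponding $d+1$ measures is $B_{ij}=\mathbf 1_{P_{ij}}/|P_{ij}|$. Since $P_{ij}$ is a fundamental domain for a sublattice of $\Z^{1+d}$ of index $|P_{ij}|$, we have
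\begin{equation}\label{eq:unity}
\sum_kB_{ij}(z-k)=1
\end{equation}
off the mesh. The faces of $k+P_{ij}$ lie in the mesh, so $B_{ij}(\cdot-k)$ is constant on each mesh cell. In particular, each mesh cell lies in a translate of $P_{ij}$, and has diameter at most $\rho$.

The derivative $\partial_{\xi_i}\mu_i$, where $\partial_\xi=\xi\cdot\nabla_z$, is the Dirac mass at $0$ minus the Dirac mass at $\xi_i$. Writing $\delta_iF(k)=F(k)-F(k-\xi_i)$ and summing by parts, we obtain
\begin{equation}\label{eq:hessian}
\partial_{\xi_i}\partial_{\xi_j}QF=\sum_k\delta_i\delta_jF(k)\,B_{ij}(\cdot-k)\,,\qquad i\neq j\,.
\end{equation}
These derivatives determine the Hessian linearly. Indeed, if a bilinear form $H$ vanishes on all pairs $(\xi_i,\xi_j)$ with $i\neq j$, then $H(\xi_i,\cdot)=0$ for each $i$, because the remaining vectors span $\R^{1+d}$, and hence $H=0$. Thus \eqref{item:constant} follows from \eqref{eq:unity} and \eqref{eq:hessian}.

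It likewise suffices to test \eqref{item:flat} on the pairs $(\xi_i,\xi_j)$ with $i\neq j$. If $i\leq d$ or $j\leq d$, both sides vanish. If $i,j>d$, then $\delta_i\delta_jF(k)=g(k_d)-2g(k_d-1)+g(k_d-2)$, and $P_{ij}\subset\{0\leq x_d\leq1\}$. Only terms with $k_d=n$ then contribute to \eqref{eq:hessian}, and we conclude by \eqref{eq:unity}.

For \eqref{item:approx}, take $F(k)=f(hk)$, so that
\[
h^{-2}\delta_i\delta_jF(k)=\int_0^1\!\!\int_0^1(\partial_{\xi_i}\partial_{\xi_j}f)\bigl(h(k-\alpha\xi_i-\alpha'\xi_j)\bigr)\,d\alpha\,d\alpha'\,.
\]
By \eqref{eq:unity} and \eqref{eq:hessian}, $\partial_{\xi_i}\partial_{\xi_j}Q_hf(z)$ is an average of values of $\partial_{\xi_i}\partial_{\xi_j}f$ at points within distance $2\rho h$ of $z$.
\end{proof}

By Lemmas~\ref{lem:potential} and~\ref{lem:spline}, \emph{any} state-valued function $F$ on the lattice yields a subsolution $\LL QF$ which is constant on mesh cells. We will use this freedom to localize shear flows.

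\subsection{Shear flows}

\begin{lemma}[\bf A shear flow with prescribed stress]\label{lem:shear}
Let $R=\diag(b_1,\dots,b_{d-1},0)$ with $b_i\geq0$, and let $b=\max_ib_i$. There is a state-valued function $F=(Z,Y)$ on $\Z^{1+d}$, with $|Z|\les b^{1/2}$ and $|Y|\les b$, such that $\LL QF=(w,S)$ satisfies $S=w\otimes w-R$.
\end{lemma}

\begin{proof}
Let $W\colon\Z\to\R^d$ have period $2(d-1)$, and run through the vectors $\pm\sqrt{(d-1)b_i}\,e_i$, $1\leq i\leq d-1$, in each period. Then $W$ has average $0$ and $W\otimes W$ has average $R$. The periodic sequence
\[
\Psi(n)=\bigl(W(n)\,,\ W(n)\otimes W(n)-R\bigr)
\]
thus has average zero. It takes values in the linear space $E$ of states $(v,M)$ with $v\cdot e_d=0$ and $Me_d=0$.

The second difference operator is invertible on mean-free sequences of period $2(d-1)$. Applying its inverse to each component, we find a periodic sequence $g$ with
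\[
g(n)-2g(n-1)+g(n-2)=\Psi(n)\,,
\]
whose vector part is $\les b^{1/2}$ and whose matrix part is $\les b$. Set $F(k)=g(k_d)$. By Lemma~\ref{lem:spline}\eqref{item:flat}, on the slab $n<x_d<n+1$ the function $QF$ has the same Hessian as $\frac12x_d^2\Psi(n)$. This polynomial solves \eqref{eq:linear}, because $\Psi(n)\in E$. By Lemma~\ref{lem:potential}, $\LL QF=\Psi(n)$ on the slab.
\end{proof}

\section{Proving the inductive proposition}\label{sec:step}

\subsection{The construction on a single cell}

\begin{lemma}[\bf Moving the stress into a boundary layer]\label{lem:cell}
There is a constant $K=K(d)\geq2$ with the following property. Let $0<\ell'\leq\ell$ and $\sigma>0$. Let $\Omega\subset\R^{1+d}$ be an $(\ell,\sigma)$-cell, and let $\bar U=(\bar v,\bar M)$ be a state of amplitude at most $\sigma$. Then there exist a subsolution $(w,S)$ on $\R^{1+d}$, which is a step function vanishing outside $\Omega$, and finitely many disjoint $(\ell',K\sigma)$-cells in $\Omega$, called its children, such that:
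\begin{enumerate}[(1)]
\item\label{item:exact} $\bar U+(w,S)$ is constant and of amplitude at most $K\sigma$ on each child, and is exact almost everywhere in the rest of $\Omega$;
\item\label{item:count} for every $t$, at most $K(\ell/\ell')^{d-1}$ children have a nonempty slice at time $t$;
\item\label{item:bounds} $|w|\leq K\DD(\bar U)^{1/2}$, $|S|\leq K\sigma^2$, and $|Dw(t)|\leq K\sigma\ell^d/\ell'$ for every $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Normalization.} Choose an orthogonal matrix $O$ such that
\[
\bar M-\bar v\otimes\bar v=\bar p\,\Id+\sigma^2ORO^T\,,\qquad R=\diag(b_1,\dots,b_{d-1},0)\,,\qquad b_i\geq0\,,
\]
where $\bar p$ is the smallest eigenvalue of the left side. Then $b=\max_ib_i=\DD(\bar U)/\sigma^2\leq4$. Put $h=\ell'/\rho$, and introduce the variables
\[
\tilde t=\sigma t/h\,,\qquad\tilde x=O^T(x-\bar vt)/h\,.
\]
Given a subsolution $(\tilde w,\tilde S)$ in these variables, define
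\begin{equation}\label{eq:Galilei}
w=\sigma O\tilde w(\tilde t,\tilde x)\,,\qquad S=\sigma^2O\tilde S(\tilde t,\tilde x)O^T+\bar v\otimes w+w\otimes\bar v\,.
\end{equation}
This is a subsolution in $(t,x)$. Indeed, $\div w=0$, and the term $-\bar v\cdot\nabla w$ which arises in $\partial_tw$ cancels with $\div(\bar v\otimes w+w\otimes\bar v)=\bar v\cdot\nabla w$. Moreover,
\begin{equation}\label{eq:newstress}
\bar M+S-(\bar v+w)\otimes(\bar v+w)=\bar p\,\Id+\sigma^2O\bigl(R+\tilde S-\tilde w\otimes\tilde w\bigr)O^T\,.
\end{equation}
The change of variables sends a hyperplane $\{x\cdot\nu=ct+c'\}$ to one of speed $|c-\bar v\cdot\nu|/\sigma$. The image $\tilde\Omega$ of $\Omega$ is therefore an $(L,2)$-cell, with $L=\ell/h=\rho\ell/\ell'\geq1$.

\textbf{Step 2: Truncation.} We work in the new variables until Step 4. Let $\gamma(z)$ be the distance in $\R^{1+d}$ from $z$ to the complement of $\tilde\Omega$. With $F$ from Lemma~\ref{lem:shear}, set
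\[
F_*(k)=\begin{cases}F(k)&\text{if }\gamma(k)>2\rho\,,\\0&\text{otherwise}\,,\end{cases}\qquad\qquad(\tilde w,\tilde S)=\LL QF_*\,.
\]
By Lemmas~\ref{lem:potential} and~\ref{lem:spline}\eqref{item:constant}, this is a subsolution which is constant on mesh cells, and
\begin{equation}\label{eq:amplitude}
|\tilde w|\les b^{1/2}\les1\,,\qquad|\tilde S|\les1\,.
\end{equation}
Since $B$ is supported in $\{|z|\leq\rho\}$, we have $QF_*=0$ on $\{\gamma<\rho\}$, and $QF_*=QF$ on $\{\gamma>3\rho\}$. Hence $(\tilde w,\tilde S)$ is a step function with compact support in $\tilde\Omega$, and
\begin{equation}\label{eq:interior}
\tilde S=\tilde w\otimes\tilde w-R\qquad\text{on }\{\gamma>3\rho\}\,.
\end{equation}
We define the children to be those sets $G\cap\tilde\Omega$, with $G$ a mesh cell, which contain a point where $\gamma\leq3\rho$. They are disjoint and finite in number. Up to a null set, they cover the part of $\tilde\Omega$ where \eqref{eq:interior} does not apply. Since mesh cells have diameter at most $\rho$, we have $\gamma\leq4\rho$ on every child.

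\textbf{Step 3: Counting.} Fix $\tilde t$, and suppose that $(\tilde t,\tilde x)$ belongs to a child. Some point within distance $4\rho$ of it violates one of the inequalities which define $\tilde\Omega$. Write this inequality as $\tilde x\cdot\nu<c\tilde t+c'$, with $|\nu|=1$ and $|c|\leq2$. At the point $(\tilde t,\tilde x)$ we then have
\[
\tilde x\cdot\nu\geq c\tilde t+c'-12\rho\,,
\]
so $\tilde x+12\rho\nu\notin\tilde\Omega(\tilde t)$. Thus $\tilde x$ is within distance $12\rho$ of the boundary of the convex set $\tilde\Omega(\tilde t)$. By Lemma~\ref{lem:cover}, the slices of all the children at time $\tilde t$ are covered by $\les L^{d-1}$ balls of radius $13\rho$. Each such ball meets $\les1$ hyperplanes of the mesh, and hence $\les1$ mesh cells. The number of children present at time $\tilde t$ is therefore $\les L^{d-1}$.

Next, $\tilde w(\tilde t,\cdot)$ vanishes outside a ball of radius $L$, and jumps only across the traces of mesh hyperplanes at time $\tilde t$. These traces form finitely many families of parallel hyperplanes in $\R^d$, each family having a fixed spacing. So $\les L$ of them meet the ball, each in a set of $(d-1)$-dimensional measure $\les L^{d-1}$. By \eqref{eq:amplitude},
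\begin{equation}\label{eq:variation}
|D\tilde w(\tilde t)|\les L^d\,.
\end{equation}

\textbf{Step 4: Return to the original variables.} Define $(w,S)$ by \eqref{eq:Galilei}, and carry the children back into $\Omega$. Their slices have diameter at most $\rho h=\ell'$. Each of their faces lies either in a face of $\Omega$, or in a hyperplane $\{(x-\bar vt)\cdot O\nu=c\sigma t+c'h\}$ with $|c|\les1$, which comes from the mesh. All faces thus have speed $\les\sigma$.

By \eqref{eq:amplitude}, we have $|w|\les\sigma b^{1/2}=\DD(\bar U)^{1/2}\les\sigma$ and $|S|\les\sigma^2$. Together with \eqref{eq:newstress} and \eqref{eq:interior}, this gives \eqref{item:exact}. Step 3 gives \eqref{item:count}. Finally, \eqref{eq:variation} yields
\[
|Dw(t)|\les\sigma h^{d-1}L^d\les\sigma\ell^d/\ell'\,,
\]
which completes \eqref{item:bounds}. All implicit constants depend only on $d$, so a sufficiently large $K=K(d)$ works.
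\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
For each $\Omega\in\CC_q$, apply Lemma~\ref{lem:cell} to a lift of $\Omega$ to $\R^{1+d}$, with
\[
\bar U=U_q|_\Omega\,,\qquad\ell=\lambda_q^{-1}\,,\qquad\ell'=\lambda_{q+1}^{-1}\,,\qquad\sigma=\sigma_q\,.
\]
Let $(w_{q+1},S_{q+1})$ be the sum of the resulting subsolutions, periodized in $x$. Let $U_{q+1}=U_q+(w_{q+1},S_{q+1})$, and let $\CC_{q+1}$ consist of all the children. The summands are supported in disjoint cells. Each velocity summand has zero integral, since it is divergence-free with compact support in $\R^d$. Thus (H1) is preserved.

Item \eqref{item:exact} of the lemma gives (H2) and (H3) at level $q+1$. By item \eqref{item:count}, the number of children present at any one time is at most
\[
K(\lambda_{q+1}/\lambda_q)^{d-1}N_q=N_{q+1}\,,
\]
which is (H4). The bounds \eqref{eq:step} follow from item \eqref{item:bounds}, because at most $N_q$ summands are nonzero at any one time. \qed

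\section{The base case}\label{sec:base}

We prove Proposition~\ref{prop:base} by applying the spline to a smooth potential. The spatial average of $M$ cannot be produced by a periodic potential, so we treat it separately.

\textbf{Step 1: A smooth potential.} Choose smooth, divergence-free, mean-free fields $u^0$ and $u^T$ within distance $\epsilon/4$ in $L^2$ of $v_{\rm start}$ and $v_{\rm end}$, respectively. For $\tau\in\{0,T\}$, let $p^\tau$ solve $-\Delta p^\tau=\div\div(u^\tau\otimes u^\tau)$ on $\T^d$, and set
\[
M^\tau=u^\tau\otimes u^\tau+p^\tau\,\Id\,,\qquad V^\tau=u^\tau-(t-\tau)\div M^\tau\,.
\]
Since $\div\div M^\tau=0$, the pair $(V^\tau,M^\tau)$ is a smooth subsolution. At time $\tau$ it equals the exact state $(u^\tau,M^\tau)$. Let $m^\tau$ be the spatial average of $M^\tau$. Then
\[
\Phi^\tau=\Delta^{-1}(V^\tau,M^\tau-m^\tau)
\]
is also a smooth subsolution, so $\LL\Phi^\tau=(V^\tau,M^\tau-m^\tau)$ by Lemma~\ref{lem:potential}. Fix a smooth function $\chi(t)$ which equals $0$ for $t\leq T/4$ and $1$ for $t\geq3T/4$, and put $\Phi=(1-\chi)\Phi^0+\chi\Phi^T$.

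\textbf{Step 2: Changing the average.} Write $m^T-m^0=\sum_\zeta c_\zeta\,\zeta\otimes\zeta$, where $\zeta$ ranges over the vectors $e_i$ and $e_i+e_j$, $i<j$, in $\R^d$. Since $d\geq2$, each $\zeta$ is orthogonal to some $\kappa_\zeta\in\Z^d\setminus\{0\}$. Define
\[
\theta(y)=\frac T4+\frac T{2\pi}\dist(y,2\pi\Z)\,,\qquad m(t,x)=m^0+\sum_\zeta c_\zeta\,\mathbf 1_{\{t>\theta(\kappa_\zeta\cdot x)\}}\,\zeta\otimes\zeta\,.
\]
The coefficient of $\zeta\otimes\zeta$ is invariant under translations in the direction $\zeta$. Hence $\div m=0$, and $(0,m)$ is a subsolution on $\R\times\T^d$. We have $m=m^0$ for $t<T/4$, and $m=m^T$ for $t>3T/4$. The jumps of $m$ lie on the hyperplanes
\begin{equation}\label{eq:planes}
t\pm\frac T{2\pi}\kappa_\zeta\cdot x\in\frac T4+T\Z\,.
\end{equation}
These form a locally finite family which is periodic in $x$, and none of them is horizontal.

\textbf{Step 3: Discretization.} Let $h=2\pi/n$, with $n$ a large integer, and set
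\[
U_0=\LL Q_h\Phi+(0,m)\,.
\]
This is a subsolution, and it is periodic in $x$ by the choice of $h$. Its velocity consists of spatial derivatives of a periodic function, and so has zero mean. By Lemma~\ref{lem:spline}\eqref{item:approx}, for $\tau\in\{0,T\}$ we have
\[
U_0(\tau,\cdot)\longrightarrow\LL\Phi^\tau(\tau,\cdot)+(0,m^\tau)=(u^\tau,M^\tau)
\]
uniformly as $h\to0$. The limit is exact and $\DD$ is continuous. We may therefore fix $h\leq1/\rho$ so that \eqref{eq:base} holds.

Remove from $\R^{1+d}$ the mesh dilated by the factor $h$, together with the hyperplanes \eqref{eq:planes}. The components of what remains are cells of diameter at most $\rho h\leq1$, and $U_0$ is constant on each of them. Let $\CC_0$ consist of the components which meet $[0,T]\times\R^d$, taken modulo translations by $2\pi\Z^d$. This family is finite, and it covers $[0,T]\times\T^d$ apart from its faces. Let $N_0$ be its cardinality. Let $\sigma_0\geq1$ bound the speeds of all the faces and the amplitudes of the finitely many values of $U_0$ on these cells. Then (H1)--(H4) hold at level $0$. \qed

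\appendix

\section{Two elementary lemmas}\label{sec:appendix}

\begin{lemma}[\bf Interpolation]\label{lem:interpolation}
Let $1\leq r<\infty$ and $0<s<1/r$. For $f\in L^\infty\cap BV(\T^d)$,
\begin{equation}\label{eq:interpolation}
\norm{f}_{B^s_{r,\infty}}\leq3\norm{f}_{L^\infty}^{1-1/r}\norm{f}_{L^1}^{1/r-s}\norm{f}_{BV}^s\,.
\end{equation}
Moreover, every step function on $\R\times\T^d$ is continuous in time with values in $B^s_{r,\infty}$.
\end{lemma}

\begin{proof}
The $L^1$ norm of $f(\cdot+y)-f$ is bounded both by $2\norm f_{L^1}$ and by $|y|\norm f_{BV}$. Hence
\[
\norm{f(\cdot+y)-f}_{L^r}^r\leq\bigl(2\norm f_{L^\infty}\bigr)^{r-1}\bigl(2\norm f_{L^1}\bigr)^{1-sr}\bigl(|y|\norm f_{BV}\bigr)^{sr}\,.
\]
Together with $\norm f_{L^r}^r\leq\norm f_{L^\infty}^{r-1}\norm f_{L^1}$ and $\norm f_{L^1}\leq\norm f_{BV}$, this proves \eqref{eq:interpolation}.

Let $\Omega$ be a cell. Its slices are convex polytopes with a bounded number of faces and bounded diameter, so $\mathbf 1_{\Omega(t)}$ is bounded in $BV$. No face of $\Omega$ is horizontal. Thus, for each $t_0$ and almost every $x$, the function $t\mapsto\mathbf 1_\Omega(t,x)$ is constant near $t_0$. By dominated convergence, $t\mapsto\mathbf 1_{\Omega(t)}$ is continuous in $L^1$. Now apply \eqref{eq:interpolation} to $\mathbf 1_{\Omega(t)}-\mathbf 1_{\Omega(t_0)}$.
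\end{proof}

\begin{lemma}[\bf Covering a convex boundary]\label{lem:cover}
Let $L\geq1$, and let $P\subset\R^d$ be a nonempty open convex set of diameter at most $L$. Then $\partial P$ can be covered by $\les L^{d-1}$ balls of radius $1$.
\end{lemma}

\begin{proof}
Enclose $\overline P$ in an open ball of radius $2L$, and cover the boundary sphere by $\les L^{d-1}$ sets of diameter less than $1$. The nearest point projection onto $\overline P$ is $1$-Lipschitz. It maps the sphere onto $\partial P$, because an outward normal ray from any point of $\partial P$ meets the sphere.
\end{proof}

\end{document}
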